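\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\FP}{\mathbf{P}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\jt}{\langle t\rangle}
\newcommand{\Fb}{F^{\flat}}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Decay of large solutions of the Boltzmann equation]{Decay of Large Solutions of the Boltzmann Equation in $\R^3_x$}
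\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that DiPerna--Lions solutions of the hard sphere Boltzmann equation in $\R^3_x$ converge strongly to the Maxwellian for all data of finite relative entropy. For integrable perturbations of any size, the part of the solution below a fixed multiple of the Maxwellian decays at the optimal rate $t^{-3/4}$, in a time integrated sense and up to logarithms. We also obtain explicit rates in the periodic box. No a priori bound on the solution is assumed.
\end{abstract}

\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section{Introduction}

We study the Boltzmann equation for hard spheres,
\begin{equation}\label{boltz}
\pa_tF+v\cdot\na_xF=Q(F,F),\qquad F(0,x,v)=F_0(x,v).
\end{equation}
The unknown $F(t,x,v)\ge0$ is the density of particles with position $x\in\R^3$ and velocity $v\in\R^3$. The collision operator is
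\[
Q(F,F)(v)=\int_{\R^3}\int_{\mathbb S^2}|v-v_*|\,(F'F'_*-FF_*)\,d\sigma\,dv_*,
\]
where $d\sigma$ is the uniform probability measure and $F_*,F',F'_*$ are the values of $F$ at $v_*$ and at
\[
v'=\tfrac12(v+v_*)+\tfrac12|v-v_*|\sigma,\qquad v'_*=\tfrac12(v+v_*)-\tfrac12|v-v_*|\sigma .
\]
The state at spatial infinity is $\mu(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$. The relative entropy and its spatial density are
\[
H(F)=\int\eta\,dx,\qquad \eta=\int\Big(F\log\frac F\mu-F+\mu\Big)dv .
\]
We use the entropy production only through its lower bound
\begin{equation}\label{defD}
D(F)=\int d(v)\,dv,\qquad d(v)=\iint|v-v_*|\big(\sqrt{F'F'_*}-\sqrt{FF_*}\big)^2d\sigma\,dv_* .
\end{equation}

Suppose that $H(F_0)\le H_0<\infty$. By a \emph{solution} we mean a function $F\ge0$, weakly continuous in $t\ge0$ with values in $L^1_{\rm loc}$ and equal to $F_0$ at $t=0$, with the following three properties.
\begin{itemize}
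\item[(S1)] $\mu(\pa_t+v\cdot\na_x)\beta(F/\mu)=\beta'(F/\mu)Q(F,F)$ in distributions, whenever $\beta\in C^1[0,\infty)$ and $\beta'$ has compact support.
\item[(S2)] $H(F(t))\le H_0$ for all $t$, and $\int_0^\infty\!\int D(F)\,dx\,dt\le H_0$.
\item[(S3)] There are measures $\mathfrak m(t)$ on $\R^3_x$, with values in the non-negative symmetric matrices and with $\int\tr\mathfrak m(t)\le2H_0$, such that
\[
\pa_t\!\int F\,dv+\na_x\cdot\!\int vF\,dv=0,\qquad \pa_t\!\int vF\,dv+\na_x\cdot\Big(\int v\otimes v\,F\,dv+\mathfrak m\Big)=0 .
\]
\end{itemize}
Every $F_0\ge0$ with finite relative entropy launches such a solution. This is the theorem of DiPerna and Lions \cite{DL}, extended to the present setting by Lions \cite{Li}, with (S3) due to Lions and Masmoudi \cite{LM}; see \cite[Chapter 2]{SR}. The solutions are not known to be unique or bounded, or to conserve energy. We ask whether they return to $\mu$, and how fast.

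\subsection{Previous Results and Our Approach}
For small, regular and integrable perturbations of $\mu$ the answer is classical. The perturbation decays in $L^2$ like $t^{-3/4}$, the rate of the heat equation \cite{U,NI}. Similar theorems now hold for many models. The starting point of this work is the one of Strain and Zhu \cite{SZ} for the Vlasov--Poisson--Landau system in $\R^3_x$, which builds on \cite{G,St}. Their proof joins a linear decay theory to non-linear energy inequalities through Duhamel's formula, and it needs smallness at each non-linear step. The condition of small amplitude can be traded for small entropy and related integral conditions \cite{DHWY}.

Much less is known for large data. Compactness gives convergence to equilibrium on bounded spatial domains, without a rate \cite{De,Li}. Desvillettes and Villani \cite{DV} obtained rates in bounded domains for solutions that obey uniform smoothness, moment and positivity bounds; see also \cite{GMM}. The recent work \cite{Lee} lowers the required regularity in the periodic box, but it relies on pointwise envelopes. Such bounds are not known for large data.

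For the Navier--Stokes equations the corresponding question goes back to Leray, and it has been answered. Weak solutions tend to zero in $L^2$ \cite{Ka,Ma}, and for integrable data they decay at the rate of the heat equation \cite{Sc,Wi}. We prove the kinetic counterparts of these two facts. To our knowledge they include the first rates of convergence to equilibrium for general large solutions of the inhomogeneous Boltzmann equation.

The main obstacle is that $F$ may form very small and very dense clumps. Therefore we truncate $F$ at a multiple of $\mu$ and call the result $\Fb$. It solves
\[
(\pa_t+v\cdot\na_x)\Fb=Q(\Fb,\Fb)+e,
\]
with an error $e$ that conserves neither mass, momentum nor energy. The dense regions contribute about $\sqrt{DZ}$ to $e$, where $Z$ is the rate of collisions between $\Fb$ and $F$. The entropy bound controls the integral of this term over $[0,T]$ only by $\sqrt T$. Our main estimate is
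\begin{equation}\label{key}
\int_0^T\!\!\iint|e|\,dv\,dx\,dt\lesssim(\log T)^2 .
\end{equation}

It rests on an alternative. A dense clump that produces little entropy is close to a Maxwellian. If this Maxwellian is cold, then $\Fb$ is very small there, and so is $Z$. If it is warm, then $Z$ is bounded by $(\det A)^{1/3}$, where $A$ is the mass-momentum tensor of the excess $F-\Fb$. The divergence of $A$ consists of moments of $e$. Hence Serre's compensated integrability \cite{Se1,Se2} bounds $\iint Z$ by the power $4/3$ of the left side of \eqref{key}. Because of the square root in $\sqrt{DZ}$, the resulting inequality is sublinear, and it closes for data of any size. We then follow the scheme of \cite{SZ}, with a bootstrap in time integrability in place of smallness.

Several other tools are borrowed. The use of $\sqrt F$ and of truncations relative to $\mu$ comes from the theory of hydrodynamic limits \cite{BGL,GS}. The smoothing effect of two successive collisions on measures was observed by Abrahamsson \cite{Ab}. The interactive functional is Kawashima's \cite{Kaw}, and the splitting of the linearized operator is that of \cite{Mo,GMM}. Serre himself applied his inequality to solutions of the Boltzmann equation with finite mass \cite{Se1}.

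\subsection{Notation}
Let $\jv=(1+|v|^2)^{1/2}$. For a function $f$ of $v$ we write
\[
|f|_2^2=\int f^2\mu\,dv,\qquad |f|_\nu^2=\int\jv f^2\mu\,dv,
\]
and for a function of $(x,v)$ we write $\|f\|^2=\int|f|_2^2\,dx$. The projection onto $\operatorname{span}\{1,v,|v|^2\}$ in $L^2(\mu\,dv)$ is $\FP$, and $f^\perp=f-\FP f$. Maxwellians are written as $e^p$ with $p$ in this span, on which we fix a norm $|p|$.

For $1\le p\le2$ we define
\[
\|h\|_{\CX_p}=\int\jv^4\|h(\cdot,v)\|_{L^p_x}\,dv,\qquad \|h\|_{\CX}=\int\jv^4\|h(\cdot,v)\|_{L^1_x+L^2_x}\,dv .
\]
Then $\CX_p\subset\CX$. On functions with bounded spatial frequency, the norm of $L^1_x+L^2_x$ is equivalent to that of $L^2_x$.

Fix a concave non-decreasing $C^1$ function $\beta$ with $\beta(z)=z$ for $z\le2$ and $\beta'(z)=0$ for $z\ge3$. We set
\begin{gather*}
G=F/\mu,\qquad \Fb=\mu\beta(G),\qquad g=\beta(G)-1,\\
\CQ=\beta'(G)Q(F,F),\qquad e=\CQ-Q(\Fb,\Fb),\qquad \Lambda=\|\sqrt F-\sqrt\mu\|_{L^2_v}.
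\end{gather*}
Thus $|g|\le2$, $\Fb\le\min(F,3\mu)$, and (S1) reads
\begin{equation}\label{eqg}
\mu(\pa_t+v\cdot\na_x)g=\CQ .
\end{equation}
The inequalities $(\sqrt z-1)^2\le z\log z-z+1$ and $zy\le z\log z-z+e^y$ give
\begin{equation}\label{elem}
|g|_2^2\lesssim\Lambda^2\le\eta,\qquad \int(F-\Fb)\,dv\lesssim\eta,\qquad \int_{|v|>V}\jv^2F\,dv\lesssim\eta+e^{-V^2/8}
\end{equation}
for all $V\ge0$. Here $A\lesssim B$ means $A\le CB$, and $A\approx B$ means $A\lesssim B\lesssim A$. From Section \ref{sec:nonlin} on, the constants may depend on $H_0$.

\subsection{Main Theorem}

\begin{theorem}\label{main}
Let $H(F_0)\le H_0<\infty$, and let $F$ be any solution of \eqref{boltz}.

(1) We have
\begin{equation}\label{conv}
\lim_{t\to\infty}\|\sqrt{F(t)}-\sqrt\mu\|_{L^2(\R^3_x\times\R^3_v)}=0 .
\end{equation}

(2) Suppose also that $\|F_0-\mu\|_{L^1_{x,v}}\le H_0$. Fix $K\ge1$ and let $h_K=\min(F,K\mu)-\mu$. Then for all $T\ge2$,
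\begin{equation}\label{rate}
\int_0^T\Big(\|h_K(t)\|_{\CX}^{4/3}+\|\mu^{-1/2}h_K(t)\|_{L^2_{x,v}}^2\Big)dt\le C(\log T)^{c_0},
\end{equation}
and
\begin{equation}\label{lograte}
\frac1T\int_0^T\|\sqrt{F(t)}-\sqrt\mu\|^2_{L^2_{x,v}}\,dt\le\frac C{\log T}.
\end{equation}
The exponent $c_0$ is absolute, and $C$ depends only on $H_0$ and $K$.
\end{theorem}

\begin{remark}
By \eqref{rate}, for each $\varepsilon>0$ we have
\[
\|h_K(t)\|_\CX\le t^{-3/4+\varepsilon}
\]
for all $t\in[T,2T]$ outside a set of measure $O(T^{1-\varepsilon})$. The exponent $4/3$ in \eqref{rate} cannot be lowered. Indeed, small smooth perturbations with non-zero total mass decay exactly like $t^{-3/4}$, and for them the integral grows like $\log T$.
\end{remark}

\begin{remark}
The power rate concerns $\min(F,K\mu)$. For the mass above this level we prove only \eqref{conv} and \eqref{lograte}. Heuristically, a clump of mass $1/N$ and phase space density $e^N$ has bounded entropy and can survive for a time $e^{cN}$, which suggests that \eqref{lograte} is the true uniform rate. We do not prove this. Nor do we prove that $H(F(t))\to0$, or a rate that is valid at every time. The Landau operator and the Poisson field of \cite{SZ} are not covered: Lemma \ref{lem:source} uses the angular cutoff, and Lemma \ref{lem:serre} uses the absence of a force.
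\end{remark}

The same tools give rates in the setting of \cite{DV}, without a priori bounds. On the unit torus $\T^3$, solutions are defined as above and exist by \cite{DL,LM}.

\begin{theorem}\label{torus}
Let $F$ be any solution on $\T^3_x$ with unit mass and $H(F_0)\le H_0$. There are a constant $C$ and a compact set $\mathcal M$ of non-degenerate Maxwellians $M(v)$, depending only on $H_0$, such that for $T\ge2$,
\begin{gather*}
\frac1T\int_0^T\inf_{M\in\mathcal M}\int_{\T^3}\min\big(1,\|\sqrt F-\sqrt M\|_{L^2_v}\big)\,dx\,dt\le CT^{-1/6},\\
\frac1T\int_0^T\inf_{M\in\mathcal M}\|F(t)-M\|_{L^1_{x,v}}\,dt\le\frac C{\log T}.
\end{gather*}
\end{theorem}

Section \ref{sec:local} contains estimates at a fixed point $(t,x)$. Section \ref{sec:lin} treats the linearized equation with $L^1$ data. In Section \ref{sec:nonlin} we prove \eqref{key}, and in Section \ref{sec:proof} we deduce Theorem \ref{main}. Theorem \ref{torus} is proved in Appendix \ref{app}.

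\section{Local estimates}\label{sec:local}

In this section $F\ge0$ is a function of $v$ alone with $\int\jv F\,dv<\infty$, and $D=D(F)$. We begin with distributions close to $\mu$.

\begin{lemma}\label{lem:good}
There is $\delta_0>0$ such that, if $\Lambda\le\delta_0$, then
\begin{gather}
|g^\perp|_2^2+\int|e|\,dv\lesssim D+|g|_2^4,\label{good1}\\
|g|_\nu^2\lesssim D+\Lambda^2,\qquad \int\jv F\,dv\lesssim1+D.\label{good2}
\end{gather}
Moreover there is a Maxwellian $M$ with
\begin{equation}\label{good3}
|\log M-\log\mu|\lesssim\Lambda,\qquad \int\jv(\sqrt F-\sqrt M)^2dv\lesssim D,
\end{equation}
where the first bound refers to the norm on $\operatorname{span}\{1,v,|v|^2\}$.
\end{lemma}

\begin{proof}
Let $f=\sqrt G-1$, so that $|f|_2=\Lambda$. We have
\[
\sqrt{F'F'_*}-\sqrt{FF_*}=\sqrt{\mu\mu_*}\,\big\{(f'+f'_*-f-f_*)+(f'f'_*-ff_*)\big\}.
\]
The classical coercivity of the linearized hard sphere operator gives
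\[
|f^\perp|_\nu^2\lesssim D+|f|_2^2|f|_\nu^2\lesssim D+\Lambda^2|f^\perp|_\nu^2+|\FP f|_2^4 .
\]
For small $\delta_0$ it follows that
\begin{equation}\label{gap}
|f^\perp|_\nu^2\lesssim D+|\FP f|_2^4 .
\end{equation}
Since $|g|\lesssim|f|$, this proves \eqref{good2}.

Pointwise in $v$,
\[
|g-2f|+\sqrt G\,\ind_{G>2}\lesssim\min(f^2,|f|)\lesssim(\FP f)^2+|f^\perp| .
\]
Therefore
\begin{equation}\label{excess}
|g-2f|_\nu^2+\int_{G>2}\jv F\,dv\lesssim D+|\FP f|_2^4 .
\end{equation}
In particular $|\FP f|_2^2\lesssim|g|_2^2+D$, and hence $|\FP f|_2^4\lesssim|g|_2^4+D$. This gives the bound for $g^\perp$. Next we write
\[
e=(\beta'(G)-1)Q(\Fb,\Fb)+\beta'(G)\{Q(F,F)-Q(\Fb,\Fb)\}.
\]
Both $\beta'(G)-1$ and $F-\Fb$ are supported in $\{G>2\}$. Also $|Q(\Fb,\Fb)|\lesssim\jv\mu$ and $\int F\lesssim1$. So $\int|e|\lesssim\int_{G>2}\jv F$, and \eqref{good1} follows from \eqref{excess}.

Finally let $M$ minimize $\|\sqrt F-\sqrt M\|_{L^2}$ among the Maxwellians in a fixed small neighborhood of $\mu$. Then $\|\sqrt M-\sqrt\mu\|_{L^2}\le2\Lambda$. So the first part of \eqref{good3} holds and the minimum is interior. Thus $\sqrt F-\sqrt M$ is orthogonal to $(1,v,|v|^2)\sqrt M$. We rescale $M$ to $\mu$ and apply \eqref{gap}, in which now $\FP f=0$. After decreasing $\delta_0$, this gives the second part.
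\end{proof}

The next lemma assumes no bound on the mass, energy or entropy of $F$.

\begin{lemma}\label{lem:struct}
Let $\rho=\int F\,dv>0$, and let $B(u,s)$ be a ball of smallest radius that carries the mass $\frac{19}{20}\rho$. Then
\begin{equation}\label{tail}
\int|v-u|F\,dv\lesssim\rho s+D/\rho .
\end{equation}
There is a Maxwellian $M$ with mass $\approx\rho$, mean velocity $u+O(s)$ and temperature $\approx s^2$ such that
\begin{equation}\label{struct}
\int(s+|v-u|)(\sqrt F-\sqrt M)^2dv\lesssim D/\rho .
\end{equation}
\end{lemma}

\begin{proof}
If $F(v)=\rho s^{-3}\tilde F((v-u)/s)$, then $D(F)=\rho^2sD(\tilde F)$. So we may assume that $\rho=s=1$ and $u=0$.

Let $I_r=\int_{|v|>r}|v|F\,dv$. If $|v|>10$ and $|v_*|\le1$, then $|v-v_*|\ge\frac9{10}|v|$, and both $|v'|$ and $|v'_*|$ exceed $1$ for at least half of all $\sigma$. We integrate
\[
FF_*\le2\big(\sqrt{F'F'_*}-\sqrt{FF_*}\big)^2+2F'F'_*
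\]
over these collisions, with weight $|v-v_*|$, and find
\[
\tfrac{19}{20}\cdot\tfrac9{10}\cdot\tfrac12\,I_{10}\le2D+2\iint_{|v|,|v_*|>1}|v-v_*|FF_*\le2D+\tfrac15I_1 .
\]
Since $I_1\le I_{10}+\frac12$, this proves \eqref{tail}. It also proves \eqref{struct} when $D$ is bounded below.

Let $M_*$ be the centered Maxwellian of unit mass that gives mass $\frac{19}{20}$ to the unit ball. We claim that every normalized sequence with $D(F_n)\to0$ converges to $M_*$ in $L^1$. Then \eqref{struct} for small $D$ follows from \eqref{good3}, after a dilation.

By \eqref{tail}, a subsequence converges narrowly to a probability measure $F_\infty$. Let $\Pi$ be the Markov operator that replaces $(v,v_*)$ by $(v',v'_*)$ with $\sigma$ uniform. By the Cauchy--Schwarz inequality,
\begin{equation}\label{almostinv}
\|F_n\otimes F_n-\Pi(F_n\otimes F_n)\|_{L^1(|v-v_*|\ge\varepsilon)}\le2(D(F_n)/\varepsilon)^{1/2}.
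\end{equation}
The remaining pairs are moved by $O(\varepsilon)$. Hence $F_\infty\otimes F_\infty$ is invariant under $\Pi$, that is, under all rotations of $v-v_*$ at fixed $v+v_*$. These are orthogonal maps of $\R^6$, so the invariance survives convolution with $\mu\otimes\mu$. By Boltzmann's theorem the smooth positive function $F_\infty*\mu$ is a Maxwellian. Thus $F_\infty$ is a Maxwellian or a Dirac mass. It gives mass at least $\frac{19}{20}$ to the closed unit ball and at most $\frac{19}{20}$ to every smaller open ball. So $F_\infty=M_*$.

It remains to show that the convergence is strong. Since $M_*$ has no atoms, the difference in \eqref{almostinv} tends to zero in $L^1(\R^6)$. Letting $\Pi_{ij}$ act on the variables $(v_i,v_j)$, we deduce that
\[
F_n^{\otimes3}-\Pi_{13}\Pi_{12}F_n^{\otimes3}\to0\quad\text{in }L^1(\R^9).
\]
Taking the first marginal gives
\begin{equation}\label{twocoll}
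F_n-\int k(v_1,v_2,v_3)\,dF_n^{\otimes3}\to0\quad\text{in }L^1(\R^3).
\end{equation}
Here $k(v_1,v_2,v_3)$ is the image of $d\sigma\,d\sigma'$ under the map
\[
(\sigma,\sigma')\mapsto\tfrac12(w+v_3)+\tfrac12|w-v_3|\sigma',\qquad w=\tfrac12(v_1+v_2)+\tfrac12|v_1-v_2|\sigma .
\]
Let $v_1\ne v_2$. This map has rank three unless $w=v_3$ or $\sigma'+(w-v_3)/|w-v_3|$ is parallel to $\sigma$. These exceptions form a null set. Applying the inverse function theorem near every other point, we see that $k$ is absolutely continuous and that it depends continuously in $L^1$ on $(v_1,v_2,v_3)$. So $k$ is a bounded $L^1$-valued function which is continuous almost everywhere. The integral in \eqref{twocoll} therefore converges in norm, and the claim follows.
\end{proof}

Five truncated moments are enough to recognize a Maxwellian. For $K\ge1$ let
\[
F^K=K\mu\,\beta\big(F/(K\mu)\big),\qquad m_K(F)=\int_{|v|\le1}(1,v,|v|^2)F^K\,dv .
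\]

\begin{lemma}\label{lem:rigid}
Let $M_0$ range over a compact set of Maxwellians with $M_0\le K\mu$ on the unit ball. Then, with a constant that depends on this set and on $K$,
\begin{equation}\label{rigid}
\min\big(1,\|\sqrt F-\sqrt{M_0}\|_{L^2}\big)\lesssim|m_K(F)-m_K(M_0)|+\sqrt D .
\end{equation}
In particular $\min(1,\Lambda)\lesssim\int_{|v|\le1}|g|\,dv+\sqrt D$.
\end{lemma}

\begin{proof}
Denote the right side of \eqref{rigid} by $\varepsilon$. We may assume that it is small, so that $\rho\gtrsim1$. Take $M$ from Lemma \ref{lem:struct}. We have $|F^K-M^K|\lesssim|\sqrt F-\sqrt M|$, and $\int_{|v|\le1}|v-u|^{-1}dv\lesssim1$. So \eqref{struct} gives $|m_K(F)-m_K(M)|\lesssim\sqrt D$.

Since $\beta$ is non-decreasing, $p\mapsto m_K(e^p)$ is the gradient of a convex function of the five coefficients of $p$. Its Hessian is positive definite near $p_0=\log M_0$. Hence
\[
|m_K(e^p)-m_K(e^{p_0})|\gtrsim\min(1,|p-p_0|).
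\]
It follows that $M=e^p$ with $|p-p_0|\lesssim\varepsilon$. In particular $s\approx1$, and \eqref{struct} yields \eqref{rigid}.
\end{proof}

We now estimate the truncated collision term. Let
\begin{gather*}
\nu_F(v)=\int|v-v_*|F_*\,dv_*,\qquad Z=\int\Fb\nu_F\,dv,\\
A[R]=\int(1,v)\otimes(1,v)R\,dv .
\end{gather*}
For $R\ge0$, $A[R]$ is a non-negative symmetric $4\times4$ matrix.

\begin{lemma}\label{lem:source}
We have
\begin{equation}\label{source}
|\CQ|\le d+2\sqrt{\Fb\nu_F\,d},\qquad \int|\CQ|\,dv\le D+2\sqrt{DZ},
\end{equation}
and
\begin{equation}\label{dust}
Z\lesssim1+D+\big(\det A[(F-3\mu)_+]\big)^{1/3}.
\end{equation}
\end{lemma}

\begin{proof}
With $q=\sqrt{F'F'_*}-\sqrt{FF_*}$ we have $F'F'_*-FF_*=q^2+2\sqrt{FF_*}\,q$. By concavity, $0\le\beta'\le1$ and $\beta'(G)F\le\Fb$. This proves \eqref{source}.

For \eqref{dust} we use the notation of Lemma \ref{lem:struct}, and we put $\Theta=\rho^{4/3}s^2$. By \eqref{tail},
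\[
\nu_F\lesssim\rho(s+|v-u|)+D/\rho .
\]
Moreover $\int\Fb\le\rho$ and $\Fb\le\min(2M,3\mu)+2(\sqrt F-\sqrt M)^2$. Thus \eqref{struct} gives
\[
Z\lesssim D+Z_0,\qquad Z_0=\rho\int\min(M,\mu)(s+|v-u|)\,dv .
\]
Clearly $Z_0\lesssim\rho^2s$. From $\min(M,\mu)\le M^{1/4}\mu^{3/4}$ we also get
\[
Z_0\lesssim\rho^{5/4}s^{1/4}\min(1,s^3)\le\rho^{5/4}s^{15/8}=\Theta^{15/16}\le1+\Theta .
\]
Fix a small $\kappa>0$. If $D\ge\kappa\rho^2s$ or $\Theta\le1/\kappa$, we are done.

Otherwise \eqref{struct} shows that $\|F-M\|_{L^1}\lesssim\sqrt\kappa\,\rho$. Furthermore
\[
\frac1\rho\int\min(M,3\mu)\,dv\lesssim\min\big(\rho^{-1},\rho^{-1/2}s^{-3/2}\big)\le\rho^{-2/3}s^{-1}=\Theta^{-1/2}\le\sqrt\kappa .
\]
So $\|(F-3\mu)_+-M\|_{L^1}\lesssim\sqrt\kappa\,\rho$. Put $w=(v-u)/s$. For small $\kappa$ we obtain
\[
\int_{|w|\le1}(1,w)\otimes(1,w)(F-3\mu)_+\,dv\gtrsim\rho\,{\rm Id}.
\]
The linear map $(1,w)\mapsto(1,v)$ has determinant $s^3$. Therefore
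\[
\det A[(F-3\mu)_+]\gtrsim\rho^4s^6=\Theta^3,
\]
which proves \eqref{dust}.
\end{proof}

\section{Linear decay theory}\label{sec:lin}

Write $Q(\mu+h,\mu+h)=\CL h+Q(h,h)$. Then $\CL=-\nu+\CK$, where $\nu=\nu_\mu\approx\jv$ and $\CK$ is an integral operator in $v$. Let $U(t)$ be the semigroup generated by $\CL-v\cdot\na_x$. We call $h$ \emph{microscopic} if $\int(1,v,|v|^2)h\,dv=0$. We use two known results.

\begin{itemize}
\item[(L1)] (\cite{EP,U}; see also \cite{UY}.) For $\xi\in\R^3$, the operator $e^{t(\CL-i\xi\cdot v)}$ is a contraction on $L^2(\mu^{-1}dv)$, and its norm is at most $Ce^{-ct\min(1,|\xi|^2)}$. For $|\xi|\le1$ its norm on microscopic functions is at most $C(|\xi|e^{-ct|\xi|^2}+e^{-ct})$.
\item[(L2)] (\cite[Section 4]{GMM}.) One has $\CK=\CA+\CB$, where $\CA$ has a kernel in $C_c^\infty(\R^6)$ and $\int\jv^4|\CB h|\,dv\le\theta\int\jv^4\nu|h|\,dv$ for some $\theta<1$.
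\end{itemize}

\begin{proposition}\label{prop:lin}
Let $1\le p\le2$ and $\sigma_p=\frac32(\frac1p-\frac12)$. Then
\begin{equation}\label{lin1}
\|U(t)h\|_\CX\lesssim\jt^{-\sigma_p}\|h\|_{\CX_p}.
\end{equation}
If $h$ is microscopic, then
\begin{equation}\label{lin2}
\|U(t)h\|_\CX\lesssim\jt^{-\sigma_p-1/2}\|\mu^{-1/2}h\|_{L^p_xL^2_v}.
\end{equation}
\end{proposition}

\begin{proof}
Let $U_0$ and $U_\CB$ be generated by $-v\cdot\na_x-\nu$ and $-v\cdot\na_x-\nu+\CB$. By (L2) and Minkowski's inequality, both decay exponentially on $\CX_p$. With $*$ denoting convolution in time,
\begin{equation}\label{duh}
U=U_\CB+U*\CA U_\CB=U_\CB+U_\CB*\CA U,\qquad U_\CB=U_0+U_\CB*\CB U_0 .
\end{equation}
Let $\Delta_\lambda$ be the Fourier multiplier in $x$ with symbol $\phi(\xi/\lambda)$, where $\phi$ is smooth, equals $1$ for $|\xi|\le1$, and vanishes for $|\xi|\ge2$. It commutes with all these operators.

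For fixed $\lambda$, (L1) and the Hausdorff--Young inequality give
\[
\|\mu^{-1/2}\Delta_\lambda U(t)h\|_{L^2_{x,v}}\lesssim\jt^{-\sigma_p}\|\mu^{-1/2}h\|_{L^p_xL^2_v},
\]
with a further factor $\jt^{-1/2}$ if $h$ is microscopic. The left side controls the norm of $\CX_2$. We also have $\|\mu^{-1/2}\CA h\|_{L^p_xL^2_v}\lesssim\|h\|_{\CX_p}\lesssim\|\mu^{-1/2}h\|_{L^p_xL^2_v}$. By the first identity in \eqref{duh}, both assertions hold for $\Delta_\lambda U$.

It now suffices to show that $(1-\Delta_\lambda)U$ decays exponentially on $\CX_p$ for large $\lambda$. Let $a$ be the kernel of $\CA$, and let $b$ be the kernel of $\CA$ or of $\CB$. For $t>0$, the operators $\CA U_0(t)\CA$ and $\CB U_0(t)\CA$ act by convolution in $x$ and integration in $v_*$ against
\[
k_t(x,v,v_*)=t^{-3}b(v,x/t)\,e^{-t\nu(x/t)}a(x/t,v_*).
\]
The functions $k_t(\cdot,\cdot,v_*)$ form a compact subset of $\CX_1$. So $(1-\Delta_\lambda)k_t\to0$ in $\CX_1$ as $\lambda\to\infty$, uniformly in $v_*$. Let $W=\CA U_\CB$, so that $W*W=(\CA U_\CB\CA)*U_\CB$. By the last identity in \eqref{duh} and dominated convergence, there are $c>0$ and $\lambda$ with
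\[
\int_0^\infty e^{ct}\|(1-\Delta_{\lambda/2})(W*W)(t)\|_{\CX_p\to\CX_p}\,dt\le\tfrac12 .
\]
The operator $Y=(1-\Delta_\lambda)\CA U$ satisfies
\[
Y=(1-\Delta_\lambda)(W+W*W)+\big((1-\Delta_{\lambda/2})W*W\big)*Y .
\]
Hence $Y$ decays exponentially. By \eqref{duh}, so does $(1-\Delta_\lambda)U$.
\end{proof}

\section{Non-linear space-time inequalities}\label{sec:nonlin}

Let $F$ be a solution and let $T\ge2$. In this section $\iint$ is the integral over $[0,T]\times\R^3_x$. For a number $\delta\in(0,\delta_0]$, to be fixed in Lemma \ref{lem:macro}, we define the bad set
\[
\Omega=\{(t,x):0\le t\le T,\ \Lambda(t,x)>\delta\}.
\]
We first split $\CQ=\CQ_1+\CQ_2$ in such a way that
\begin{equation}\label{split}
\int|\CQ_1|\,dv\lesssim D+\ind_\Omega\sqrt{DZ},\qquad \int\frac{\CQ_2^2}{\jv\mu}\,dv\lesssim D,
\end{equation}
with constants independent of $\delta$. Outside $\Omega$ we have $\nu_F\lesssim\jv(1+D)$ by \eqref{good2}. If in addition $D\le1$, we split according to the two terms in the first bound of \eqref{source}. At all other points we take $\CQ_2=0$ and use the second bound.

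Write $\FP g=a+b\cdot v+c|v|^2$. Let $J=(1-\Delta_x)^{-1}$, and let $[a]^2=(\na a,J\na a)$, where the inner product is that of $L^2_x$. The dissipation rate is
\[
n(t)=[a]^2+[b]^2+[c]^2+\|g^\perp\|^2\lesssim1 .
\]
We shall estimate
\[
N=\int_0^Tn\,dt,\qquad S=\iint\!\!\int|\CQ_1|\,dv,\qquad E=\iint\!\!\int|e|\,dv,
\]
and $|\Omega|$. All four are finite. Indeed $Z\lesssim1+\eta$ by \eqref{elem}, and $\eta\ge\delta^2$ on $\Omega$.

We have $\|(1-J)a\|_{L^2}+\|\na Ja\|_{L^2}\le2[a]$, and $g$ is bounded both pointwise and in the norm $\|\cdot\|$. The Gagliardo--Nirenberg inequality, applied to $J(a,b,c)$, therefore gives
\begin{equation}\label{GN}
\int|g|_2^{10/3}dx\lesssim n(t),\qquad \|g\|\le\|J\FP g\|+C\sqrt{n(t)} .
\end{equation}

\begin{lemma}\label{lem:macro}
If $\delta=\delta(H_0)$ is small, then $N+E\lesssim1+S+|\Omega|$.
\end{lemma}

\begin{proof}
Since $\CQ_1$ is only integrable, we must use bounded test functions. Every linear functional on the polynomials of degree at most three has the form $p\mapsto\int p\,\varphi\mu\,dv$ with $\varphi\in C_c^\infty(\R^3)$. Let $r$ stand for moments $\int g^\perp\varphi\mu\,dv$, and let $\varsigma$ stand for moments $\int\CQ\varphi\,dv$, with such $\varphi$.

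We test \eqref{eqg} with the functions that represent the coefficient of $v_i^3$, the trace-free part of the Hessian at the origin, and the coefficient of $v_i$. The first two of these functionals vanish on the range of $\FP$. We obtain
\begin{align*}
\pa_tr^{(1)}+\na c&=\na\cdot r+\varsigma,\\
\pa_tr^{(2)}+\na b+(\na b)^T-\tfrac23(\na\cdot b)\,{\rm Id}&=\na\cdot r+\varsigma,\\
\pa_t\tilde b+\na a&=\na\cdot r+\varsigma .
\end{align*}
Here $r^{(1)},r^{(2)}$ are of type $r$, and $\tilde b=b+r$. The coefficients of $1$ and of $v_1^2$ give in the same way moments $\tilde a=a+r$ and $\tilde c=c+r$ of $g$. Their time derivatives are combinations of $\na(a,b,c)$, $\na r$ and $\varsigma$. For small $\kappa>0$ let
\[
\mathcal I=(r^{(1)},J\na\tilde c)+(r^{(2)},J\na\tilde b)+\kappa(\tilde b,J\na\tilde a),\qquad|\mathcal I|\lesssim\|g\|^2\lesssim1 .
\]

In $d\mathcal I/dt$, each $\varsigma$ is paired with $J\na$ of a moment of $g$. Such a function is $O(\sqrt n)$ in $L^2_x$. It is also bounded, because $J\na$ has an integrable kernel. By \eqref{split} we arrive at
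\begin{multline*}
\frac{d\mathcal I}{dt}+[c]^2+[b]^2+\kappa[a]^2\\
\le C\Big(\|g^\perp\|+\kappa[b]+\Big(\int D\,dx\Big)^{1/2}\Big)\sqrt n+C\|\CQ_1\|_{L^1_{x,v}} .
\end{multline*}
The computation is justified by mollifying in $x$. We fix $\kappa$ small, integrate in time, and use (S2):
\[
N\lesssim1+S+\iint|g^\perp|_2^2 .
\]
On $\Omega$ we have $|g^\perp|_2\lesssim1$ and $\int|e|\,dv\lesssim1+\int|\CQ_1|\,dv$. Outside $\Omega$ we use \eqref{good1}, together with $|g|_2^4\lesssim\delta^{2/3}|g|_2^{10/3}$ and \eqref{GN}. The result is
\[
N+E\le C(1+S+|\Omega|+\delta^{2/3}N),
\]
with $C$ independent of $\delta$. We choose $\delta$ so that the last term is absorbed.
\end{proof}

From now on $\delta$ is fixed. Dispersion shows that the bad set is small.

\begin{lemma}\label{lem:bad}
We have $|\Omega|\lesssim1+S$.
\end{lemma}

\begin{proof}
For a suitable constant $C$, the function $w=(|g|-C\Lambda)_+$ satisfies
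\[
\int_{|v|\le1}w^2\,dv\lesssim D .
\]
Where $\Lambda\le\delta_0$ this follows from \eqref{good3}, and elsewhere $w=0$.

Let $t\ge\tau$. We integrate \eqref{eqg} along the characteristics and get
\begin{align*}
\int_{|v|\le1}|g(t,x,v)|\,dv\le{}&C\int_{|v|\le1}\Lambda(t-\tau,x-\tau v)\,dv+\int_{|v|\le1}w(t-\tau,x-\tau v,v)\,dv\\
&+C\int_0^\tau\!\!\int_{|v|\le1}|\CQ|(t-t',x-t'v,v)\,dv\,dt' .
\end{align*}
The first term is at most $C\tau^{-3/2}\|\Lambda(t-\tau)\|_{L^2_x}\lesssim\tau^{-3/2}$. By \eqref{split} and (S2), the other two are at most $\psi_1+\psi_2$, where
\[
\iint\psi_1\lesssim\tau S,\qquad\iint\psi_2^2\lesssim1+\tau^2 .
\]
Fix $\tau=\tau(H_0)$ large. Lemma \ref{lem:rigid} then shows that $\psi_1+\psi_2+\sqrt D\gtrsim\delta$ on $\Omega\cap\{t\ge\tau\}$, and we apply Chebyshev's inequality. The rest of $\Omega$ has measure at most $\tau H_0/\delta^2$.
\end{proof}

We come to the dense regions. Serre's inequality \cite{Se1,Se2} states that a compactly supported smooth field $A$ of non-negative symmetric $4\times4$ matrices on $\R^4$ satisfies
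\begin{equation}\label{serre}
\int_{\R^4}(\det A)^{1/3}\le C\Big(\int_{\R^4}|\Div A|\Big)^{4/3},
\end{equation}
where $\Div$ is the row-wise divergence. By mollification and Fatou's lemma, it remains true when $A$ and $\Div A$ are measures, with the absolutely continuous part of $A$ on the left.

\begin{lemma}\label{lem:serre}
We have $\displaystyle\iint\big(\det A[(F-3\mu)_+]\big)^{1/3}\lesssim\big((1+E)\log T\big)^{4/3}$.
\end{lemma}

\begin{proof}
We have no bound for $ve$ in $L^1$, so we localize in $x$ and cut off in $v$. For $V\ge1$ let
\[
R_V=F-\ind_{|v|\le V}\Fb,\qquad A_V=A[R_V]+\begin{pmatrix}0&0\\0&\mathfrak m\end{pmatrix}.
\]
Then $A_V\ge A[(F-3\mu)_+]$. By \eqref{elem}, $|A[R_V]|\lesssim V^2\eta+e^{-V^2/8}$. From (S3), \eqref{eqg} and the collision invariants of $Q(\Fb,\Fb)$ we obtain
\[
\Div_{t,x}A_V=-\int_{|v|\le V}(1,v)\,e\,dv+\int_{|v|>V}(1,v)\,Q(\Fb,\Fb)\,dv .
\]
The last integral is $O(e^{-V^2/8})$.

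Tile $\R^3$ by cubes $C_i$ of side $T$. Choose smooth cutoffs $0\le\chi_i\le1$, supported in $(0,T)\times2C_i$ and equal to $1$ on $[1,T-1]\times C_i$, with
\[
|\na_x\chi_i|\lesssim1/T,\qquad|\pa_t\chi_i|\lesssim\ind_{t\le1}+\ind_{t\ge T-1}.
\]
Put
\[
\omega_i=\iint|\na_{t,x}\chi_i|\,(\eta+\tr\mathfrak m)+\iint\chi_i\int|e|\,dv .
\]
By (S2) and (S3), $\sum_i\omega_i\lesssim1+E$. The total mass of $\Div(\chi_iA_V)$ is at most $C(V^2\omega_i+T^4e^{-V^2/8})$.

For each $i$ we choose $V^2=8\log(3+T^4/\omega_i)$, or we let $V\to\infty$ if $\omega_i=0$. The mass is then at most $C(\omega_i+\omega_i^{3/4})\log T$. Now \eqref{serre} gives
\[
\int_1^{T-1}\!\!\int_{C_i}\big(\det A[(F-3\mu)_+]\big)^{1/3}dx\,dt\lesssim(\log T)^{4/3}(\omega_i^{4/3}+\omega_i),
\]
and we sum over $i$.

To include the two end intervals, replace the unit transition layers of $\chi_i$ in time by layers of length $\varepsilon$. The bound for $\sum_i\omega_i$ is unchanged, since it uses only $\int\sup_x|\pa_t\chi_i|\,dt\lesssim1$. We conclude by letting $\varepsilon\to0$.
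\end{proof}

\begin{proposition}\label{prop:key}
We have $N+E+|\Omega|\lesssim(\log T)^2$.
\end{proposition}

\begin{proof}
Lemmas \ref{lem:macro} and \ref{lem:bad} give $N+E+|\Omega|\lesssim1+S$. By \eqref{dust} and Lemma \ref{lem:serre},
\[
\iint\ind_\Omega Z\lesssim|\Omega|+1+\big((1+E)\log T\big)^{4/3}\lesssim\big((1+S)\log T\big)^{4/3}.
\]
By \eqref{split}, (S2) and the Cauchy--Schwarz inequality,
\[
S\lesssim1+\Big(\iint\ind_\Omega Z\Big)^{1/2}\lesssim\big((1+S)\log T\big)^{2/3}.
\]
Since $S$ is finite, $S\lesssim(\log T)^2$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

Fix $T\ge2$. We write $A\lessapprox B$ if $A\le C(H_0)(\log T)^cB$ with an absolute exponent $c$. All norms in time are taken on $[0,T]$. Let
\[
V^2=16\log T,\qquad h=\ind_{|v|\le V}\,\mu g .
\]
Then $\|\mu g-h\|_{\CX_2}\lesssim e^{-V^2/8}\|g\|\lesssim T^{-2}$. By \eqref{eqg},
\begin{equation}\label{eqh}
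(\pa_t+v\cdot\na_x-\CL)h=Q(h,h)+\ind_{|v|\le V}\,e+\mathcal R,
\end{equation}
where $\mathcal R=\ind_{|v|\le V}Q(\Fb,\Fb)-Q(\mu+h,\mu+h)$.

Only collisions with $|v|^2+|v_*|^2>V^2$ contribute to $\mathcal R$. Its integrand is at most $C|v-v_*|\mu\mu_*(|g|+|g_*|+|g'|+|g'_*|)$. So $\|\mathcal R\|_{\CX_2}\lesssim e^{-V^2/8}\|g\|\lesssim T^{-2}$. The term $Q(h,h)$ is microscopic. Since $|v-v_*|\le2V$ on the support of its integrand, the Cauchy--Schwarz inequality gives
\[
\|\mu^{-1/2}Q(h,h)\|_{L^2_v}\lesssim V|g|_2^2 .
\]

Let $y(t)=\|h(t)-U(t)h(0)\|_\CX$. Duhamel's formula for \eqref{eqh} and Proposition \ref{prop:lin} show that, for $t\le T$ and $1\le p\le2$,
\begin{equation}\label{yineq}
y\lessapprox\jt^{-3/4}*\|e\|_{L^1_{x,v}}+\jt^{-\sigma_p-1/2}*\big\||g|_2^2\big\|_{L^p_x}+T^{-1}.
\end{equation}

\begin{lemma}\label{lem:L4}
We have $\|y\|_{L^4}\lessapprox1$, and
\begin{gather}
\|g(t)\|\le\|\mu^{-1/2}U(t)h(0)\|_{L^2_{x,v}}+C\big(y(t)+\sqrt{n(t)}+T^{-2}\big),\label{g1}\\
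\|g(t)\|\lesssim\|h(t)\|_\CX+\sqrt{n(t)}+T^{-2}.\label{g2}
\end{gather}
\end{lemma}

\begin{proof}
Take $p=5/3$ in \eqref{yineq}, so that $\sigma_p+\frac12=\frac{13}{20}$. By Proposition \ref{prop:key} and \eqref{GN}, the norms of $\|e\|_{L^1_{x,v}}$ in $L^1$ and of $\||g|_2^2\|_{L^{5/3}_x}$ in $L^{5/3}$ are $\lessapprox1$. The same is true of $\jt^{-13/20}$ in $L^{20/13}$. Since $\frac35+\frac{13}{20}=1+\frac14$, Young's inequality bounds $y$ in $L^4$.

The operator $J$ maps $L^1_x+L^2_x$ into $L^2_x$, so that $\|J\FP f\|\lesssim\|\mu f\|_\CX$. Also $\|J\FP f\|\le\|f\|$. Now \eqref{g1} and \eqref{g2} follow from \eqref{GN}.
\end{proof}

To remove the truncation we use the following bound. On $\{G\le L\}$, with $L\ge10$, we have $(\sqrt G-1)^2\le Lg^2$. The integral of $F$ over $\{G>L\}$ is at most $CH_0/\log L$. Hence
\begin{equation}\label{untrunc}
\|\sqrt F-\sqrt\mu\|_{L^2_{x,v}}^2\lesssim L\|g\|^2+\frac1{\log L}.
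\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
\textit{Step 1. Integrable perturbations.}
Since $|\mu g|\le|F-\mu|$, we have $\|h(0)\|_{\CX_1}\lesssim V^4\lessapprox1$. So $\|U(t)h(0)\|_\CX\lessapprox\jt^{-3/4}$. By Lemma \ref{lem:L4}, the function $z(t)=\|h(t)\|_\CX$ satisfies $\|z\|_{L^4}\lessapprox1$.

We now use \eqref{yineq} with $p=1$, together with \eqref{g2}:
\[
z\lessapprox\jt^{-3/4}+\jt^{-3/4}*\big(\|e\|_{L^1_{x,v}}+n\big)+\jt^{-5/4}*z^2 .
\]
By Proposition \ref{prop:key}, the first two terms are $\lessapprox1$ in $L^{4/3}$ and in $L^2$. The kernel $\jt^{-5/4}$ lies in $L^1\cap L^{4/3}$. From the bound for $z^2$ in $L^2$ we first obtain $\|z\|_{L^2}\lessapprox1$. Then $z^2$ is controlled in $L^1$, and we obtain $\|z\|_{L^{4/3}}\lessapprox1$. Using \eqref{g2} once more,
\[
\int_0^T\big(\|\mu g\|_\CX^{4/3}+\|g\|^2\big)dt\lessapprox1 .
\]
Since $|h_K|\le K\mu|g|$, this is \eqref{rate}. Inequality \eqref{untrunc} with $L=10\sqrt T$ then gives \eqref{lograte}.

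\smallskip
\textit{Step 2. Convergence along a sequence of times.}
From here on we assume only that $H(F_0)\le H_0$. By Lemma \ref{lem:L4} and Proposition \ref{prop:key}, $\|y+\sqrt n\|_{L^4}\lessapprox1$. Hence \eqref{g1} provides a time $t\in[T/2,3T/4]$ with
\begin{equation}\label{goodtime}
\|g(t)\|\le\|\mu^{-1/2}U(t)h(0)\|_{L^2_{x,v}}+CT^{-1/5}.
\end{equation}
The first term on the right is at most
\[
\|\mu^{-1/2}U(t)(\mu g(0))\|_{L^2_{x,v}}+\|\ind_{|v|>V}\,g(0)\| .
\]
By (L1) and dominated convergence, this tends to zero as $T\to\infty$. Therefore
\begin{equation}\label{liminf}
\liminf_{t\to\infty}\|g(t)\|=0 .
\end{equation}

\smallskip
\textit{Step 3. Convergence for all times.}
Time translates of $F$ are solutions with the same $H_0$, and $U(t)$ is a contraction on $L^2(\mu^{-1}dx\,dv)$. So \eqref{goodtime} has the following consequence. For all $t_1\ge0$ and $T\ge2$ there is $t\in[t_1+T/2,t_1+3T/4]$ with
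\[
\|g(t)\|\le\|g(t_1)\|+CT^{-1/5}.
\]
Fix $\ell\ge2$ and let $t_2>t_1+\ell$. We apply this statement repeatedly, each time with $T$ equal to the distance that remains to $t_2$. That distance is at least halved in every step, so the errors form a geometric series. We reach a time $t'\in[t_2-\ell,t_2]$ with
\begin{equation}\label{almostmono}
\|g(t')\|\le\|g(t_1)\|+C\ell^{-1/5}.
\end{equation}

It remains to pass from $t'$ to $t_2$. At every point $(t,x)$ we have
\[
\int|g||\CQ|\,dv\lesssim D+\sqrt{D\eta}.
\]
Where $\Lambda\le\delta$ this follows from \eqref{split} and \eqref{good2}. Elsewhere it follows from \eqref{source} and $Z\lesssim1+\eta\lesssim\eta$. We multiply \eqref{eqg} by $g$ and integrate. With $\CD=\int_{t_2-\ell}^{t_2}\int D\,dx\,dt$ this gives
\[
\|g(t_2)\|^2\le\|g(t')\|^2+C\big(\CD+\sqrt{\ell\CD}\big).
\]
By (S2), $\CD\to0$ as $t_2\to\infty$. Thus \eqref{almostmono} yields
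\[
\limsup_{t\to\infty}\|g(t)\|\le\|g(t_1)\|+C\ell^{-1/5}
\]
for all $t_1$ and $\ell$. By \eqref{liminf}, $\|g(t)\|\to0$. Finally \eqref{untrunc} gives \eqref{conv}.
\end{proof}

\appendix
\section{The periodic box}\label{app}

\begin{proof}[Proof of Theorem \ref{torus}]
We first choose $\mathcal M$. By the entropy bound, $\rho=\int F\,dv$ is equi-integrable on $\T^3$, uniformly in time. Its integral is $1$. So there are $c_1,C_1>0$ such that, at each time, the set
\[
\mathcal G(t)=\{x:\rho\ge\tfrac14,\ \eta\le C_1\}
\]
has measure at least $c_1$. For $x\in\mathcal G(t)$ the functions $F(t,x,\cdot)$ form a tight and equi-integrable family. If moreover $D$ is small, then \eqref{tail} forces $s\gtrsim1$. By \eqref{struct}, $F$ is then close in $L^1_v$ to the Maxwellian of Lemma \ref{lem:struct}. By tightness, this Maxwellian lies in a compact set $\mathcal M$ that depends only on $H_0$. Fix $K$ such that $M\le K\mu$ on the unit ball for all $M\in\mathcal M$.

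Let $I=[t_0,t_0+\tau]$ with $\tau\ge1$, and let $\CD_I=\int_I\int D\,dx\,dt$. The proof of \eqref{source} applies to $F^K$. With \eqref{elem} it shows that $(\pa_t+v\cdot\na_x)F^K$ has $L^1$ norm $O(\sqrt{\tau\CD_I})$ on $I\times\T^3\times\R^3$. So for $t\in I$, $F^K(t)$ is within $O(\sqrt{\tau\CD_I})$ in $L^1_{x,v}$ of the free solution with datum $F^K(t_0)$.

For $k\ne0$ and $\psi$ supported in the unit ball, Plancherel's theorem gives
\[
\int_\R\Big|\int e^{-itk\cdot v}\psi(v)\,dv\Big|^2dt\lesssim|k|^{-1}\|\psi\|_{L^2}^2 .
\]
We apply this to the Fourier coefficients of the free solution. Let $\bar m$ be the spatial mean of $m_K(F(t_0))$. Then
\[
\frac1\tau\int_I\!\int_{\T^3}\big(|m_K(F)-\bar m|+\sqrt D\big)\,dx\,dt\lesssim\varepsilon_I:=\tau^{-1/2}+\sqrt{\tau\CD_I}.
\]
Suppose that $\varepsilon_I$ is small. There are $t\in I$ and $x\in\mathcal G(t)$ at which the integrand is $O(\varepsilon_I)$. The Maxwellian $M_I\in\mathcal M$ attached to this point satisfies $|m_K(M_I)-\bar m|\lesssim\varepsilon_I$. Lemma \ref{lem:rigid} now gives
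\[
\frac1\tau\int_I\!\int_{\T^3}\min\big(1,\|\sqrt F-\sqrt{M_I}\|_{L^2_v}\big)\,dx\,dt\lesssim\varepsilon_I .
\]
If $\varepsilon_I$ is not small, this holds trivially with any $M_I\in\mathcal M$.

We divide $[0,T]$ into equal intervals of length $\tau\approx T^{1/3}$. Since $\sum_I\CD_I\le H_0$, the mean of the numbers $\varepsilon_I$ is $O(\tau^{-1/2}+\tau T^{-1/2})=O(T^{-1/6})$. This is the first assertion.

For the second, we may take $T$ large. Outside a subset of $[0,T]\times\T^3$ of relative measure $O(T^{-1/12})$ we have $\|F-M_I\|_{L^1_v}\lesssim T^{-1/12}$. On that subset we use $\rho\lesssim L+\eta/\log L$ with $L=T^{1/24}$.
\end{proof}

\end{document}
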